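\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\BC}{\mathbb{C}}\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gon}{\operatorname{gon}}\newcommand{\Div}{\operatorname{div}}
\newcommand{\ddc}{\operatorname{dd^c}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}

\begin{document}

\title{Torsion packets, gonality and Hurwitz curves}
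\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Qiu states that only finitely many Hurwitz curves have a point $x$ such that $(2g-2)x$ is a canonical divisor up to torsion. We deduce it from a Manin--Mumford bound that is sublinear in the genus for curves of large gonality and small height. If a torsion packet on a curve of genus $g$ over a number field contains $n$ points whose cotangent lines have height at most $H$, then the gonality is $O(H^{18}(1+g/n)^{42})$. We bound this height for all Galois Belyi curves. We also obtain a converse to the Manin--Drinfeld theorem: a normal subgroup of the modular group of level $\ell$, $6\nmid\ell$, with finite cuspidal divisor class group has index $O(\ell^{124})$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{$\BQ$-subcanonical points}

Let $X$ be a connected smooth projective curve of genus $g\geq2$ over $\ol\BQ$, with canonical divisor $K_X$. Two points are in the same \emph{torsion packet} if their difference is torsion in the Jacobian. A point $x$ is \emph{$\BQ$-subcanonical} if $(2g-2)x-K_X$ is torsion, and then $X$ is also called $\BQ$-subcanonical.

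Such a point makes the Faber--Pandharipande 0-cycle on $X^2$ vanish for a trivial reason. Qiu \cite{Qiu} proved the vanishing of this cycle, predicted by Beilinson and Bloch, for Shimura curves, including congruence Hurwitz curves. Qiu also conjectured \cite[Section 4.2]{Qiu} that the trivial reason applies to only finitely many Hurwitz curves. We prove this conjecture. The orbit of a $\BQ$-subcanonical point on a Hurwitz curve has at least $12(g-1)$ points, all in one torsion packet. So we are led to ask when a torsion packet can have size comparable to $g$.

\subsection{Torsion packets and gonality}

Torsion packets are finite by Raynaud \cite{Ray}, and their size is bounded in terms of $g$ by K\"uhne \cite{Kuh}. Looper, Silverman and Wilms \cite{LSW} gave the bound $16g^2+32g+124$ for complex curves not definable over $\ol\BQ$. Yu, Yuan and Zhou \cite{YYZ} gave a polynomial bound in general. For Jacobians with complex multiplication, Coleman \cite{Col} gave the bound $pg$, where $p$ is a suitable prime of good reduction. Hyperelliptic curves have packets with $2g+2$ points, so a sublinear bound must involve something like the gonality $\gon(X)$. Ours also involves a height.

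Let $X$ and a finite set $\Sigma$ of its points be defined over a number field $K$. For a place $v$, let $|\cdot|=|\cdot|_v$ extend the usual absolute value of $\BQ_v$ to $\BC_v$. Let $X_v$ be the Riemann surface or Berkovich curve of $X$ over $\BC_v$. \emph{Sums over $v$ always carry the weights $[K_v:\BQ_v]/[K:\BQ]$.} Choose a local parameter $t_x\in K(X)$ at each $x\in\Sigma$.

\begin{defn}
A \emph{system of discs} around $\Sigma$ consists, for each $v$, of pairwise disjoint open neighborhoods $U_x\subset X_v$ of the points $x\in\Sigma$. Each is identified with the open unit disc by a coordinate $\zeta$ vanishing at $x$. For almost all $v$ they are required to be the residue discs in a fixed model. Write $t_x=\lambda_{x,v}\zeta+\cdots$. The \emph{height} of the system at $x$ is $-\sum_v\log|\lambda_{x,v}|$.
\end{defn}

This is the Arakelov degree of the cotangent line at $x$. For example, at finite places one may take the residue discs in the stable model of $(X,\Sigma)$.

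Throughout, the constants implied by $\ll$ and $O(\cdot)$ are absolute and effective.

\begin{thm}\label{thm:1}
Let $\Sigma$ consist of $n$ points in one torsion packet of $X$. Let $H\geq1$, and assume that there is a system of discs of height at most $H$ at every point of $\Sigma$. Then
$$\gon(X)\ll H^{18}(1+g/n)^{42}.$$
\end{thm}

So $n\ll gH^{3/7}\gon(X)^{-1/42}$ as soon as $\gon(X)/H^{18}$ exceeds an absolute constant.

\subsection{Galois Belyi curves}

Let $X\to\BP^1$ be a Galois cover with group $G$, branched over $0,1,\infty$. Its \emph{type} is the triple of ramification indices. Call the type \emph{exceptional} if, up to order, it is termwise divisible by $(2,3,6)$, $(2,4,4)$ or $(3,3,3)$. Since $K_X$ is a rational multiple of a fiber, a point is $\BQ$-subcanonical if and only if its $G$-orbit lies in one torsion packet. The next theorem has no hypothesis on heights.

\begin{thm}\label{thm:2}
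Assume that $X$ is $\BQ$-subcanonical, and let $\ell$ be the largest ramification index.

(1) We have $\gon(X)\ll\ell^{60}(\log\#G)^{18}$.

(2) If the type is not exceptional, then $\#G\ll\ell^{124}$.
\end{thm}

The type $(2,3,7)$ gives Qiu's conjecture.

\begin{cor}
The genus of a $\BQ$-subcanonical Hurwitz curve is effectively bounded. In particular, there are finitely many such curves.
\end{cor}

A normal subgroup $\Gamma\subset\mathrm{PSL}_2(\BZ)$ of finite index has a common cusp width $\ell$, its \emph{level}. In genus at least 2 it defines a cover of type $(2,3,\ell)$, which is exceptional only if $6\mid\ell$. In genus 1 the level is 6, and in genus 0 the index is at most 60. So we have the following.

\begin{cor}\label{cor:MD}
Assume that $6\nmid\ell$ and that all differences of cusps of $\Gamma$ are torsion. Then $[\mathrm{PSL}_2(\BZ):\Gamma]\ll\ell^{124}$.
\end{cor}

Differences of cusps are torsion for congruence subgroups by the Manin--Drinfeld theorem, and for Fermat curves by Rohrlich \cite{Roh}. For other subgroups there are criteria in terms of Eisenstein series \cite{Sch,MR} and individual counterexamples, such as the Heisenberg curve of Banerjee and Merel \cite{BM}. Every level $\ell\geq7$ has infinitely many normal subgroups of finite index. If $6\nmid\ell$, Corollary~\ref{cor:MD} says that all but finitely many of them are counterexamples.

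The groups $\Gamma(\ell)$ show that the exponent 124 cannot be lowered below 3, and Example~\ref{eg} shows that some restriction on the type is necessary. We have not optimized the exponents. We do not know whether $H$ can be removed from Theorem~\ref{thm:1}, and we prove no new case of the Beilinson--Bloch conjecture.

\subsection{The method}

Consider sections on $X^2$ with high multiplicity at all the points $(x,x)$, $x\in\Sigma$. If $n$ is comparable to $g$, they vanish to high order along the diagonal. Their leading forms are then divisible by a high power of $z-w$, and such a polynomial has a small lowest coefficient at the archimedean places. We feed this gain into an interpolation determinant, in the tradition of Laurent \cite{Lau} and Bost \cite{Bos}.

The torsion hypothesis makes the main terms cancel. What remains measures the clustering of $\Sigma$ at the various places, and two further estimates of the same determinant control it. One of them uses functions $\psi(z)/\psi(w)$, which contract the diagonal as in the proofs of the Bogomolov conjecture \cite{Ull,Zha2}. The outcome is a divisor of small degree with large multiplicity along the diagonal, from which we construct a map of small degree to $\BP^1$.

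\subsection{Structure of the paper}

Section~\ref{sec:val} carries out this last construction. Section~\ref{sec:green} collects the potential theory. We prove Theorem~\ref{thm:1} in Section~\ref{sec:det} and Theorem~\ref{thm:2} in Section~\ref{sec:bel}.

\section{Correspondences and gonality}\label{sec:val}

In this section $X$ is a connected smooth projective complex curve of any genus $g$, and $\Delta\subset X^2$ is the diagonal.

\subsection{The trace pairing}

Let $\Omega$ be an algebraic closure of $\BC(X)$ and $\cX=X(\Omega)\setminus X(\BC)$. The group $\Aut(\Omega/\BC)$ acts transitively on $\cX$. Finitely many points of $\cX$ can be viewed as nonconstant maps $B\to X$ from a curve $B$ with $\BC(X)\subset\BC(B)\subset\Omega$. Let $\delta(y)$ be the degree of $y$, and $\langle y,y'\rangle$ the trace of $y'_*y^*$ on $H^1(X)$, both divided by $[\BC(B):\BC(X)]$.

The pairing extends to a positive semidefinite symmetric form on finitely supported functions $W:\cX\to\BR$. The Lefschetz formula gives
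\begin{equation}\label{mum}
\langle y,y\rangle=2g\,\delta(y),\qquad \langle y,y'\rangle\leq\delta(y)+\delta(y')\quad(y\neq y'),
\end{equation}
a form of Mumford's inequality \cite{Mum}. Put $|W|=\sum|W(y)|$ and $|W|'=\sum|W(y)|\delta(y)$.

\subsection{Constructing a quotient}

\begin{prop}\label{prop:gon}
Let $Z$ be an effective $\BR$-divisor on $X^2$ that acts by zero on $H^1(X)$, has degree at most $\tau$ over each factor, and contains $\Delta$ with coefficient $1$. Then $\gon(X)\leq14401\,\tau^6$.
\end{prop}

\begin{proof}
We use induction on $g$. Since $\tau\geq1$ and $\gon(X)\leq g+1$, we may assume $g>14400\tau^6$. We may also assume that $Z$ is symmetric and contains no fibers. For $y,y'\in\cX$, let $Z_y(y')$ be the coefficient in $Z$ of the Zariski closure of $(y,y')$. Then $Z_y$ is in the kernel of the pairing, and
$$Z_y(y)=1,\qquad |Z_y|\leq\tau,\qquad |Z_y|'\leq\tau\delta(y).$$

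Call $y\neq y'$ \emph{linked} if $\langle y,y'\rangle\leq-(g/\tau)(\delta(y)+\delta(y'))$. This relation is invariant under $\Aut(\Omega/\BC)$. Every $y$ is linked to some $y'$, because
$$\sum_{y'\neq y}Z_y(y')\langle y,y'\rangle=-2g\delta(y),\qquad \sum_{y'\neq y}Z_y(y')(\delta(y)+\delta(y'))<2\tau\delta(y).$$

Let $\eta=1/(40\tau)$ and $1/2\leq a\leq1$. We claim that if $Z_{y_0}(y)\geq a$ and $y'$ is linked to $y$, then $Z_{y_0}(y')>a-2\eta$. Otherwise,
$$W=Z_{y_0}-\frac{a-\eta}{1+Z_y(y')}(Z_y+Z_{y'})$$
satisfies $W(y)\geq\eta$ and $W(y')\leq-\eta$. As $W$ is in the kernel, its positive and negative parts satisfy, by \eqref{mum},
$$0\leq\langle W_+,W_+\rangle=\langle W_+,W_-\rangle\leq|W||W|'-\eta^2(g/\tau)(\delta(y)+\delta(y')).$$
Since $Z_y(y_0)\geq1/2$, we have $\delta(y_0)\leq2\tau\delta(y)$. So $|W|\leq3\tau$ and $|W|'\leq3\tau^2(\delta(y)+\delta(y'))$. Thus $\eta^2g\leq9\tau^4$, contrary to our assumption on $g$.

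By the claim, $Z_{y_0}\geq0.9$ at all points within $2\tau$ links of $y_0$. Since $|Z_{y_0}|\leq\tau$, the classes of the equivalence relation generated by links have a common size $r$ with $2\leq r\leq2\tau$. Moreover $Z_y(y')\geq0.9$ on each class.

By invariance, sending a point to its class defines a morphism $X\to\mathrm{Sym}^rX$ whose generic fibers are the classes. So we get a map $p:X\to X'$ of degree $r$ onto a smooth curve of smaller genus. The divisor $(p\times p)_*Z$ acts by zero on $H^1(X')$ and has degrees at most $r\tau$. It contains the diagonal with coefficient at least $0.9r^2$. By induction,
$$\gon(X)\leq r\gon(X')\leq14401\,r\Big(\frac{\tau}{0.9r}\Big)^6\leq14401\,\tau^6.\qedhere$$
\end{proof}

\section{Green functions}\label{sec:green}

We work in the setting of Theorem~\ref{thm:1}. Replace $H$ by $H+1$ and shrink the archimedean discs. Then we may assume that the height is exactly $H$ at every $x$, and that the archimedean discs extend to disjoint embedded closed discs.

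Fix $0<\beta<1$ and positive numbers $\mu_x\leq\beta^2$, $x\in\Sigma$, with sum 1. They will be chosen in Section~\ref{sec:det}. Let $\chi_v$ be 1 if $v$ is archimedean and 0 otherwise, so $\sum_v\chi_v=1$.

\subsection{The Green matrix}

Fix $v$. We normalize $\ddc\log|f|=\Div f$, and use \cite{Thu} for potential theory at finite places. Let $b_x$ be $-\log|\zeta|$ on $U_x$ and 0 elsewhere. Then $\ddc b_x=\sigma_x-\delta_x$. Here $\sigma_x$ is the uniform measure on the boundary circle, or the Dirac mass at the boundary point if $v$ is finite.

Let $\mu=\sum\mu_x\sigma_x$. Let $\cG_z(w)$ be the symmetric Green function with $\ddc\cG_z=\mu-\delta_z$ and $\int\cG_z\,d\mu=0$. The function $p_y=\cG_y-b_y$ is the potential of $\sigma_y$. It is harmonic on every $U_x$. Put
$$A_{xy}=p_y(x)=\iint\cG\,d\sigma_x\,d\sigma_y.$$
This is the Dirichlet pairing of $p_x$ and $p_y$. So $A$ is symmetric and positive semidefinite, and $\sum_y\mu_yA_{xy}=0$. Put
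$$\rho_v=\sum_x\mu_xA_{xx},\qquad E_v=\rho_v+\chi_v,\qquad \Lambda_v=\sum_{x,y}\mu_x\mu_y|A_{xy}|.$$
For almost all $v$, the $\sigma_x$ coincide and $A=0$.

\begin{lem}\label{lem:glob}
We have $\sum_vE_v\leq2H$, and $\sum_vA_{xx}\geq(1-2\beta^2)H$ for every $x$.
\end{lem}

\begin{proof}
For $x\neq y$, take $f\in K(X)$ with divisor $m(y-x)$, $m>0$. Then $m^{-1}\log|f|-\cG_x+\cG_y$ is constant on $X_v$. Compare its values at $x$ and $y$, and apply the product formula to the leading coefficients of $f$. We get
$$\sum_v(A_{xx}+A_{yy}-2A_{xy})=2H.$$
Averaging over $y$ gives $\sum_v(A_{xx}+\rho_v)=2H(1-\mu_x)$. Averaging over $x$ then gives $\sum_v\rho_v\leq H$. Both claims follow.
\end{proof}

\begin{lem}\label{lem:koebe}
Let $u$ be subharmonic on $X_v\setminus\{x\}$, with $u+\log|\zeta|$ harmonic on $U_x$ and zero at $x$. Then $u\leq2\chi_v$ outside $U_x$. In particular, $A_{xy}\leq A_{xx}+2\chi_v$.
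\end{lem}

\begin{proof}
Let $M(r)$ be the maximum of $u+\log|\zeta|$ on $|\zeta|=r$, and $M=\sup_{r<1}M(r)$. By the maximum principle, $u\leq M(r)-\log r$ outside the disc $|\zeta|<r$. So $M\leq M(r)-\log r$, and $u\leq M$ outside $U_x$. If $v$ is finite, harmonic functions on a disc are constant and $M=0$. Otherwise Harnack's inequality gives $M(r)\leq\frac{2r}{1+r}M$. So $M\leq\frac{1+r}{1-r}\log\frac1r$, which tends to 2 as $r\to1$.
\end{proof}

\subsection{Oscillation}

View $\mu$ as a measure on the disjoint union of the boundaries $\partial U_y$. A function on $\Sigma$, such as $A_x:y\mapsto A_{xy}$, is then an element of $L^2(\mu)$. Let $U'_x$ be the disc $|\zeta|\leq1/2$ if $v$ is archimedean, and the set of $\BC_v$-points of $U_x$ otherwise. Put
$$\omega_x(y)=\sup_{U'_x}|p_y-A_{xy}|,\qquad \eta_x=\|\omega_x\|_2+\sup_{z\in U'_x}\|\cG_z-A_x\|_2.$$

\begin{lem}\label{lem:osc}
We have $\sum_x\mu_x\eta_x\ll\beta E_v$.
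\end{lem}

\begin{proof}
If $v$ is finite then $\eta_x=0$. Let $v$ be archimedean, and let $\cE$ denote Dirichlet energy. If $u$ is harmonic on $U_x$, its Fourier expansion shows that $\sup_{U'_x}|u-u(x)|^2$ and $\int|u-u(x)|^2d\sigma_x$ are both $\ll\cE(u|_{U_x})$. The discs are disjoint, so $\sum_x\omega_x(y)^2\ll\cE(p_y)=A_{yy}$. Hence $\sum_x\mu_x\|\omega_x\|_2^2\ll\beta^2\rho_v$.

For $z\in U'_x$, let $p_z$ be the potential of the harmonic measure of $U_x$ at $z$. It agrees with $\cG_z$ outside $U_x$, is harmonic on every $U_y$, and satisfies $p_z(y)=p_y(z)$. For $u=p_z-p_x$ we have $\cE(u)=u(z)-u(x)\ll\cE(u)^{1/2}$. Thus $\cE(p_z)\ll A_{xx}+1$, and
$$\sum_y\mu_y\int|\cG_z-p_y(z)|^2d\sigma_y\ll\beta^2(A_{xx}+1).$$
As $|p_y(z)-A_{xy}|\leq\omega_x(y)$, we get $\sum\mu_x\eta_x^2\ll\beta^2E_v$. Finally, $E_v\geq1$.
\end{proof}

For real $\phi\in L^2(\mu)$, define
\begin{equation}\label{R}
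R(\phi)=\inf_{t\geq0}\Big(t+\frac1\beta\int(\phi-t)_+d\mu\Big)=\int_0^\infty\min\Big(1,\frac{\mu\{\phi>s\}}{\beta}\Big)ds.
\end{equation}
The first expression is subadditive. Since $(\phi-t)_+\leq\phi^2/4t$, we obtain
\begin{equation}\label{Rlip}
|R(\phi)-R(\phi')|\leq\beta^{-1/2}\|\phi-\phi'\|_2.
\end{equation}

\subsection{Jensen's inequality}

Let $d>0$ be such that the $q_x=d\cdot\mu_x$ are integers. For a section $f$ of $\mathcal O(\sum q_xx)$, viewed as a rational function, put $\|f\|=|f|\exp(-\sum q_xb_x)$. On $U_x$ this is $|\zeta^{q_x}f|$. So its supremum is attained outside the discs.

\begin{lem}\label{lem:jensen}
Let the section $f$ vanish to order $k$ at $y$. For $z\in X(\BC_v)\setminus\{y\}$ and $t\in\BR$,
$$\log\|f\|(z)\leq\log\sup\|f\|-k\,(\cG_z(y)-t)_++d\int(\cG_z-t)_+d\mu.$$
\end{lem}

\begin{proof}
The function $u=(\cG_z-t)_+$ is subharmonic away from $z$. So $\ddc u+\delta_z$ is a probability measure. Also $\ddc\log\|f\|+d\cdot\mu$ is the effective divisor of the section $f$. Now use $\int\log\|f\|\ddc u=\int u\ddc\log\|f\|$.
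\end{proof}

\section{An interpolation determinant}\label{sec:det}

We prove Theorem~\ref{thm:1}. Since $\gon(X)\leq g+1$, we may assume $n\geq256$. Put $\theta=n/(2n+4g)$.

\subsection{Multiplicities at the diagonal points}

Fix $m>0$ killing all differences of points of $\Sigma$. For $d$ divisible by $m$, the bundle $\mathcal O(dx)$ is independent of $x\in\Sigma$. Let $V=V_d$ be its space of sections, of dimension $D\sim d$. For nonzero $F\in V\otimes V$, let $N(F)$ be its least multiplicity at the points $(x,x)$, $x\in\Sigma$. Put
$$\beta=\sup_{d,F}N(F)/d\leq2.$$
Counting dimensions gives $\beta\geq n^{-1/2}$.

\begin{lem}\label{lem:diag}
If $N=N(F)\geq\beta d/4$, then $F$ vanishes along $\Delta$ to an order $j\geq\theta N$.
\end{lem}

\begin{proof}
We have $2d+j(2g-2)=(\Div F-j\Delta)\cdot\Delta\geq n(N-j)$, and $nN\geq4d$.
\end{proof}

Applying Proposition~\ref{prop:gon} to $j^{-1}\Div F$, we get $\gon(X)\ll(\theta\beta)^{-6}$. So Theorem~\ref{thm:1} follows from the next proposition.

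\begin{prop}\label{prop:main}
We have $\theta^2\ll\beta^{1/3}H$.
\end{prop}

For the proof we may assume $\beta<1$. Order $\Sigma$. The \emph{index} of $F$ is the triple $(N,x,a)$ defined as follows: $N=N(F)$, $x$ is the first point where this multiplicity is attained, and $a$ is the least integer such that $z^aw^{N-a}$ occurs in the leading form at $(x,x)$. This labels the lexicographically first nonzero Taylor coefficient of $F$. By Gaussian elimination, the set $\cJ$ of indices has $D^2$ elements. It does not depend on local parameters, trivializations or the ground field.

Choose $F_0$ of degree $d_0$ with $N(F_0)\geq\beta d_0/2$. The subspace $F_0^{d/2d_0}(V_{d/2}\otimes V_{d/2})$ shows that, for large and sufficiently divisible $d$,
\begin{equation}\label{fifth}
N\geq\beta d/4\text{ for at least a fifth of the indices.}
\end{equation}

Let $\varpi_x$ be the proportion of indices located at $x$. Then $\varpi_x\leq\beta^2/2+o(1)$. From now on, $d$ tends to infinity along a sequence of factorials on which all $\varpi_x$ converge, and $o(\cdot)$ refers to this limit. Choose a rational probability vector $(\mu_x)$ close to $(\lim\varpi_x+1/n)/2$, so that for large $d$
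\begin{equation}\label{mu}
0<\mu_x\leq\beta^2,\qquad\varpi_x\leq3\mu_x.
\end{equation}
We use Section~\ref{sec:green} with these data, and identify $V$ with $H^0(X,\mathcal O(\sum q_xx))$.

\subsection{The determinant}

For each $x$, take $f_x=t_x^{-m}+\cdots$ in $K(X)$ with divisor $m(y-x)$ for some $y\in\Sigma\setminus\{x\}$. For $2g\leq a<2g+m$, take $f_{x,a}=t_x^{-a}+\cdots$ regular away from $x$, and define $f_{x,a+m}=f_xf_{x,a}$ recursively. The $f_{x,a}$ with $2g\leq a\leq q_x$, together with a fixed basis of $H^0(X,\mathcal O((2g-1)\sum x))$, form a basis of $V$.

At a place $v$, replace $f_{x,a}$ by $\wt f_{x,a}=\lambda_{x,v}^af_{x,a}=\zeta^{-a}+\cdots$. Declare the resulting basis of $V_v=V\otimes\BC_v$ orthonormal, for a hermitian or a maximum norm. Give $V_v\otimes V_v$ the tensor norm. In both cases every flag has an adapted orthonormal basis. Lemma~\ref{lem:koebe}, applied to $m^{-1}\log|\lambda_{x,v}^mf_x|$, shows that every unit vector $f\in V_v$ satisfies
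\begin{equation}\label{sup}
\log\sup\|f\|\leq2\chi_v\beta^2d+o(d).
\end{equation}

For $\nu=(N,x,a)\in\cJ$, let $c_\nu(F)$ be the coefficient of $\zeta^a\zeta'^{N-a}$ in $(\zeta\zeta')^{q_x}F$. Define
$$\cD_v=\frac1{dD^2}\log|\det(c_\nu(F))_{\nu,F}|,$$
where $F$ runs over an orthonormal basis of $V_v\otimes V_v$. There is a finite set of places, independent of $d$, outside which all entries are integral and $A=0$. There $\cD_v\leq0$, so the three estimates below hold without error terms. We may therefore sum them over $v$.

Let $\ol N\leq\beta$ be the mean of $N/d$ over $\cJ$.

\begin{lem}\label{lem:prod}
For large $d$, we have $\sum_v\cD_v\geq-H\ol N-2\beta^2H\geq-3\beta H$.
\end{lem}

\begin{proof}
Using $t_x$ and $f_{x,a}$ instead of $\zeta$ and $\wt f_{x,a}$, we get a determinant in $K^\times$. On a basis with distinct indices both matrices of coefficients are triangular. So the change of parameters multiplies the determinant by $\prod_\cJ\lambda_{x,v}^{N-2q_x}$. The change of basis multiplies it by $\prod_{x,a}\lambda_{x,v}^{2Da}$. Apply the product formula, noting that $2\sum_{x,a}a\leq(\beta^2+o(1))d^2$.
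\end{proof}

Let $T_x$ be the set of $(z,w)\in U'_x\times U'_x$ with $|\zeta(z)|=|\zeta(w)|\neq0$. Consider a basis of $V_v\otimes V_v$ whose determinant in an orthonormal basis has absolute value 1. Suppose its elements satisfy $\log\|F\|\leq d(\alpha(F)+\alpha'(x))+o(d)$ on each $T_x$. Cauchy's inequality and the expansion of the determinant give
\begin{equation}\label{cauchy}
\cD_v\leq D^{-2}\sum_F\alpha(F)+\sum_x\varpi_x\alpha'(x)+\chi_v\beta+o(1).
\end{equation}

\subsection{First estimate}

\begin{lem}\label{lem:a}
We have $\cD_v\leq-\Lambda_v/32+O(\beta E_v)+o(1)$.
\end{lem}

\begin{proof}
Fix $y\neq y'$ in $\Sigma$ and let $s_x=A_{xy}-A_{xy'}$. Put $\kappa_y=\kappa_{y'}=0$. For the other $x$ put $\kappa_x=\mu_x(\operatorname{sgn}s_x-c)/8$, where $c\in[-1,1]\cap\BQ$ makes $\sum\kappa_x=0$. Then $|\kappa_x|\leq\mu_x/4$. Since $\sum\mu_xs_x=0$,
$$\gamma_{yy'}:=\sum_x\kappa_xs_x\geq\frac18\sum_x\mu_x|s_x|-O\big(\beta^2(A_{yy}+A_{y'y'})\big).$$
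Also $\sum_{y'}\mu_{y'}|A_{xy}-A_{xy'}|\geq|A_{xy}|$. So
\begin{equation}\label{gam}
\sum_{y\neq y'}\mu_y\mu_{y'}\gamma_{yy'}\geq\Lambda_v/8-O(\beta^2\rho_v).
\end{equation}

By the torsion hypothesis, there is a function $\psi$ with divisor $-d\sum\kappa_xx$. Up to a constant, $\log|\psi|=d\sum\kappa_x\cG_x$. For $a\geq q_y/2$ and $a'\geq q_{y'}/2$, multiply the basis element $\wt f_{y,a}(z)\wt f_{y',a'}(w)$ by
$$\frac{\psi(z)}{\psi(y)}\cdot\frac{\psi(y')}{\psi(w)}.$$
Do this for every pair $(y,y')$. The function $\wt f_{y,a}(\psi/\psi(y)-1)$ has a pole of order less than $a$ at $y$, and of order at most $q_x/4$ at any other $x$. The same holds in the second variable. Give $\wt f_{x,a}$ the weight $a/q_x$, and the fixed basis elements the weight 0. Then the change of basis is unitriangular for the total weight.

On $T_x$, the logarithm of the absolute value of the multiplier is at most $d(-\gamma_{yy'}+\eta_x)$. The elements modified for $(y,y')$ form a proportion $\mu_y\mu_{y'}/4+o(1)$ of the basis. Now apply \eqref{sup}, \eqref{cauchy} and \eqref{gam}, and bound $\sum\varpi_x\eta_x$ by \eqref{mu} and Lemma~\ref{lem:osc}.
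\end{proof}

\subsection{Second estimate}

Put $R_v=\sum_x\varpi_xR(A_x)$. We will use the following expansion twice. For $y\in\Sigma$, choose an orthonormal basis $(u_i)$ of $V_v$ whose elements have distinct orders $k_i$ at $y$ as sections. A unit vector $F$ of multiplicity at least $M$ at $(y,y)$ can be written
\begin{equation}\label{exp}
F=\sum_{k_i+k_{i'}\geq M}c_{ii'}\,u_i\otimes u_{i'},\qquad|c_{ii'}|\leq1.
\end{equation}

\begin{lem}\label{lem:b}
We have $\cD_v\leq-\beta^{2/3}R_v/4+O(\Lambda_v+\beta E_v)+o(1)$.
\end{lem}

\begin{proof}
Let $M=\lfloor\beta^{2/3}d\rfloor$ and $\phi_x=(A_x-\omega_x)_+$. In each term of \eqref{exp}, one factor has order at least $M/2$ at $y$. Apply Lemma~\ref{lem:jensen} with $t=0$ to that factor, and \eqref{sup} to both. For $z\in U'_x$ we have $\cG_z(y)_+\geq\phi_x(y)$. So on $T_x$,
\begin{equation}\label{schwarz}
\log\|F\|\leq-\tfrac12M\phi_x(y)+d\big(\|A_x\|_1+\eta_x+4\chi_v\beta^2\big)+o(d).
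\end{equation}

Draw $k=\lceil1/\beta\rceil$ points of $\Sigma$ independently with law $(\mu_y)$. Number them $y_1,\dots,y_k$ so that $A_{y_iy_i}$ is nonincreasing, and put $\Phi(x)=\max_i\phi_x(y_i)$. Let $W_i\subset V_v\otimes V_v$ be the subspace with multiplicity at least $M$ at $(y_1,y_1),\dots,(y_i,y_i)$. Choose an orthonormal basis adapted to this flag.

For its elements in $W_k$, \eqref{schwarz} holds with $\Phi(x)$ in place of $\phi_x(y)$. At most $M^2$ elements lie in $W_{i-1}\setminus W_i$. For them, \eqref{schwarz} holds with $\Phi(x)-A_{y_iy_i}-2\chi_v$ in place of $\phi_x(y)$. Indeed, Lemma~\ref{lem:koebe} gives $\phi_x(y_l)\leq A_{y_iy_i}+2\chi_v$ for $l\geq i$. So \eqref{cauchy} gives
$$\cD_v\leq-\tfrac12\beta^{2/3}\sum_x\varpi_x\Phi(x)+\tfrac12\beta^2\sum_i(A_{y_iy_i}+2\chi_v)+O(\Lambda_v+\beta E_v)+o(1).$$

Take expectations. The second term contributes $O(\beta E_v)$. We have $1-(1-p)^k\geq\frac12\min(1,p/\beta)$ for $0\leq p\leq1$. So by \eqref{R} and \eqref{Rlip}, the expectation of $\Phi(x)$ is at least
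$$\tfrac12R(A_x-\omega_x)\geq\tfrac12R(A_x)-\tfrac12\beta^{-1/2}\eta_x.$$
Lemma~\ref{lem:osc} finishes the proof.
\end{proof}

\subsection{Third estimate}

Inequalities of the following kind are well known, see for example \cite{BEK}.

\begin{lem}\label{lem:poly}
Let $P\in\BC[z]$ be nonzero, of degree at most $N$, and divisible by $(z-1)^j$ with $j\geq1$. Its lowest nonzero coefficient has absolute value at most $\exp(-j^2/9N)\max_{|z|=1}|P|$.
\end{lem}

\begin{proof}
Normalize the maximum to be 1. Bernstein's inequality and Taylor's formula give $|P(e^{it})|\leq(eN|t|/j)^j$. Using this for $|t|\leq j/eN$, we see that the mean of $\log|P|$ on the unit circle is at most $-j^2/\pi eN$. Apply Jensen's formula.
\end{proof}

\begin{lem}\label{lem:c}
We have
$$\cD_v\leq-\frac1{dD^2}\sum_{(N,x,a)\in\cJ}NA_{xx}+2\beta R_v-\frac{\chi_v\theta^2\beta}{180}+O(\beta^{3/2}E_v)+o(1).$$
\end{lem}

\begin{proof}
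Take an orthonormal basis with distinct indices. The determinant is then the product of the $c_\nu(F)$, where $F$ has index $\nu=(N,x,a)$. Expand $F$ as in \eqref{exp}, with $y=x$ and $M=N$. Let $z\to x$ in Lemma~\ref{lem:jensen}. The leading coefficient of $u_i$ in the coordinate $\zeta$ then has logarithmic size at most
$$k_i(t-A_{xx})+d\int(\cG_x-t)_+d\mu+2\chi_v\beta^2d+o(d).$$
Use $N\leq\beta d$, optimize over $t\geq0$, and apply \eqref{Rlip}. Every coefficient of the leading form of $F$ has logarithmic size at most
$$-NA_{xx}+2\beta d\big(R(A_x)+\beta^{-1/2}\eta_x\big)+4\chi_v\beta^2d+o(d).$$
Suppose that $v$ is archimedean and $N\geq\beta d/4$. By Lemmas~\ref{lem:diag} and~\ref{lem:poly}, the bound for the lowest coefficient $c_\nu(F)$ improves by $\theta^2\beta d/36$. Sum over $\cJ$, using \eqref{fifth}, \eqref{mu} and Lemma~\ref{lem:osc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
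Sum each of the three estimates over $v$, and use Lemmas~\ref{lem:glob} and~\ref{lem:prod}. Lemma~\ref{lem:a} gives $\sum_v\Lambda_v\ll\beta H$. Then Lemma~\ref{lem:b} gives $\sum_vR_v\ll\beta^{1/3}H$ for large $d$. Finally, Lemma~\ref{lem:c} gives
$$-H\ol N-2\beta^2H\leq-(1-2\beta^2)H\ol N-\theta^2\beta/180+O(\beta^{4/3}H)+o(1).$$
The terms $H\ol N$ cancel, and the proposition follows.
\end{proof}

\section{Galois Belyi curves}\label{sec:bel}

Let $\pi:X\to\BP^1$, $G$ and $\ell$ be as in Theorem~\ref{thm:2}, and let $t$ be the coordinate on $\BP^1$. We bound the height of a $\BQ$-subcanonical fiber, and then compare $\gon(X)$ with $\#G$. For arbitrary Belyi maps, Javanpeykar \cite{Jav} gave height bounds polynomial in the degree. We need bounds logarithmic in $\#G$.

\subsection{Discs around a fiber}

Put $r_v=|\#G|_v^2$ if $v$ is finite and $r_v=1$ otherwise. Then $-\sum_v\log r_v=2\log\#G$. The next lemma is a variant of a theorem of Dwork and Robba \cite{DR}.

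\begin{lem}\label{lem:split}
A finite \'etale $G$-torsor over the open unit disc over $\BC_v$ is trivial over the concentric open disc of radius $r_v$.
\end{lem}

\begin{proof}
We may assume that $v$ has residue characteristic $p$. After restricting and rescaling, we may assume that the torsor is given over the closed unit disc. Its algebra of functions is a free module with connection, whose horizontal sections are the locally constant functions. Dwork's transfer theorem \cite[Theorem 9.6.1]{Ked} says that its radius of convergence at 0 is at least that at a generic point.

The canonical reduction of the torsor is generically smooth. So the preimage of a generic residue disc is a disjoint union of open unit discs. Each maps by a series $\sum_{i\geq1}a_i\zeta^i$ of some degree $k$ dividing $\#G$, so $|a_k|=1$. The derivative has no zeros, so $|ia_i|\leq|a_1|$ for all $i$. In particular $|a_1|\geq|k|$. If $p\nmid k$, the map is therefore an isomorphism. Otherwise it maps $|\zeta|<|p|^{1/(p-1)}$ isomorphically onto a disc of radius at least $|kp|\geq r_v$. So the generic radius is at least $r_v$.
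\end{proof}

Let $h$ be the Weil height on $\BP^1(\ol\BQ)$.

\begin{lem}\label{lem:discs}
For $y\in\BP^1(\ol\BQ)$, there is a system of discs around $\pi^{-1}(y)$ of height at most $2\log\#G+h(y)+\log2$ at every point.
\end{lem}

\begin{proof}
If $y\neq0,1,\infty$, the cover splits over $|t-y|<r_v\min(|y|,|y-1|)$. Take the components of the preimage. By the product formula,
$$-\sum_v\log\min(|y|,|y-1|)=\sum_v\log\max(|y|,|y-1|)\leq h(y)+\log2.$$
Otherwise we may assume $y=0$, with ramification index $e$. The normalized pullback under $t=s^e$ is \'etale over $|s|<1$, so it splits over $|s|<r_v$. Thus the components over $|t|<r_v^e$ are discs on which $t=c\zeta^e$ with $|c|=r_v^e$. Their height is $2\log\#G$.
\end{proof}

\subsection{The height of a $\BQ$-subcanonical fiber}

\begin{lem}\label{lem:hy}
If $y$ is the image of a $\BQ$-subcanonical point, then $h(y)\ll\ell\log\#G$.
\end{lem}

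\begin{proof}
Pull back a symmetric theta bundle, with its canonical adelic metric, along $x\mapsto(2g-2)x-K_X$. Its height is nonnegative and vanishes on $\pi^{-1}(y)$. Its normalized curvature is the Arakelov measure at archimedean places, and Zhang's measure on the reduction graph at finite places \cite{Zha1}. Let $\nu_v$ be the pushforward of this measure to $\BP^1$, and $\nu_v^0$ the curvature for $h$.

Take the norm of the bundle under $\pi$ and divide by its degree. We get continuous functions $\phi_v$, almost all zero, with $\ddc\phi_v=\nu_v-\nu_v^0$. The function $h+\sum_v\phi_v$ is nonnegative at 0 and zero at $y$. So $h(y)\leq\sum_v(\sup\phi_v-\inf\phi_v)$.

Let $v$ be finite. Zhang's measure gives no mass to open discs. Every $\BC_v$-point of $\BP^1$ lies in an open disc of chordal radius at least $r_v^{\ell+1}$ whose preimage is a union of open discs. For points at distance less than $r_v^\ell$ from a branch point, this follows from the proof of Lemma~\ref{lem:discs}. For the others it follows from Lemma~\ref{lem:split}. So $\nu_v$ is supported within distance $-(\ell+1)\log r_v$ of the Gauss point. The slopes of $\phi_v$ are at most 1. Hence the finite places contribute $O(\ell\log\#G)$.

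Let $v$ be archimedean. The Bergman kernel increases when the domain shrinks. So in an embedded unit disc, the concentric disc of radius $r$ has Arakelov measure at most $r^2/(g(1-r^2))$. Consider a chordal ball in $\BP^1$ of small radius $s$. If its center is at distance at least $\sqrt s$ from the branch points, its preimage is covered by $\#G$ such discs with $r^2\ll s$. Otherwise the ball lies within $2\sqrt s$ of a branch point, and its preimage is covered by at most $\#G$ such discs with $r^2\ll s^{1/\ell}$. Since $\#G\leq84g$ and $\nu_v$ has mass 1, the ball has measure $O(s^{1/\ell})$. So the logarithmic potential of $\nu_v$ for the chordal distance is $O(\ell)$ everywhere, and so is the oscillation of $\phi_v$.
\end{proof}

\subsection{Gonality and the order of the group}

\begin{lem}\label{lem:group}
If the type is not exceptional, then $\#G\leq84\,\ell^3\gon(X)^2$.
\end{lem}

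\begin{proof}
Let $f$ be a function of degree $\gon(X)$. Adjoin its $G$-conjugates to $\BC(f)$ one at a time. Suppose that the field reached has degree $d$ over $\BC(f)$ and genus at most $d^2$, and that the next step has degree $k$. By the Castelnuovo--Severi inequality, the new genus is at most $kd^2+(k-1)(kd-1)\leq(kd)^2$. We end with a $G$-equivariant map $X\to X'$ of degree $\gon(X)/d$ for some $d$, where $X'$ has genus $g'\leq d^2$. Let $\ol G$ be the image of $G$ in $\Aut X'$. Then $\#G\leq\#\ol G\cdot\gon(X)/d$.

If $g'\geq2$, use the Hurwitz bound $\#\ol G\leq84d^2$. In the other cases, use the three inertia generators of $\ol G$, whose product is 1. If $g'=0$, the list of finite subgroups of $\mathrm{PGL}_2(\BC)$ gives $\#\ol G\leq60\ell^2$.

Let $g'=1$. If a generator acts as a translation, its normal closure has order at most $\ell^2$, with cyclic quotient of order at most $\ell$. So $\#\ol G\leq\ell^3$. Otherwise the generators act on the invariant differential by three nontrivial roots of unity with product 1, all fourth roots or all sixth roots. Their orders are $(2,4,4)$, $(2,3,6)$, $(3,3,3)$ or $(3,6,6)$, and the type is exceptional.
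\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $\Sigma$ be the orbit of a $\BQ$-subcanonical point. Then $n\geq\#G/\ell\geq g/\ell$. By Lemmas~\ref{lem:discs} and~\ref{lem:hy}, Theorem~\ref{thm:1} applies with $H\ll\ell\log\#G$. This gives (1). For a type that is not exceptional, Lemma~\ref{lem:group} then gives $\#G\ll\ell^{123}(\log\#G)^{36}$, and (2) follows.
\end{proof}

\begin{eg}\label{eg}
Let $E$ be the elliptic curve with $j$-invariant 0, and let $k$ be even. Adjoin the square root of a function with divisor $E[k]-k^2[0]$. The resulting double cover $X\to E$ has genus $1+k^2/2$. The group $E[k]\rtimes\BZ/6\BZ$ lifts to $X$, so $X$ is a Galois Belyi curve of type $(2,3,12)$. The ramification points of $X\to E$ have torsion differences, and their sum is a canonical divisor. So there are infinitely many $\BQ$-subcanonical curves of this type, and Corollary~\ref{cor:MD} fails at level 12.
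\end{eg}

\end{document}
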